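# Nonlinear Landau damping of the Pannekoek–Rosseland atmosphere above a specularly reflecting wall

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the two-species Vlasov–Poisson system in the 3D half space under constant gravity, above a grounded wall that reflects every particle. We prove that the neutral isothermal atmosphere is nonlinearly asymptotically stable at every density, provided that the two thermal speeds differ. The perturbed electric field is $O(t^{-2}\log t)$, and both species scatter to the freely bouncing flow.

## 1. Introduction

A basic model of a collisionless stellar atmosphere places ions and electrons in the half space $\Omega=\mathbb R^2\times(0,\infty)$, under gravity $g$ and an ambient vertical electric field $E_3$. Write $x=(y,z)$ and $v=(w,u)$, with $y,w\in\mathbb R^2$. The equations are
$$\partial_tF_\pm+v\cdot\nabla_xF_\pm+\Big(\frac{e_\pm}{m_\pm}(E_3\mathbf e_3-\nabla\phi)-g\mathbf e_3\Big)\cdot\nabla_vF_\pm=0,\qquad-\Delta\phi=\sum_\pm e_\pm\int F_\pm\,dv,\tag{1.1}$$
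where $e_+>0>e_-$. The wall is a perfect conductor and a perfect mirror:
$$\phi(t,y,0)=0,\qquad F_\pm(t,y,0,w,u)=F_\pm(t,y,0,w,-u).\tag{1.2}$$

Given temperatures $T_\pm>0$, the equations $m_\pm g-e_\pm E_3=T_\pm/L$ determine $E_3$ and a scale height $L>0$. If $n_\pm>0$ and $e_+n_++e_-n_-=0$, then
$$F_\pm=n_\pm\Big(\frac{m_\pm}{2\pi T_\pm}\Big)^{3/2}\exp\Big(-\frac{m_\pm|v|^2}{2T_\pm}-\frac zL\Big),\qquad\phi=0\tag{1.3}$$
is a steady solution. This is the atmosphere of Pannekoek and Rosseland [18].

Jin and Kim [15], following Kim [16], proved asymptotic stability of small steady states for a relativistic, magnetized version of (1.1). Jang and Kim [14] treated the Vlasov–Maxwell system. In these works gravity dominates the self-consistent force and drives the perturbation into a wall that absorbs it. In [15] a small fraction of the particles may be reflected.

Under (1.2) nothing is absorbed, and the dynamics is time reversible. Decay must come from Landau damping, around an inhomogeneous state in which every particle bounces forever.

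Nonlinear Landau damping is well developed for homogeneous equilibria [2, 10, 11, 13, 17, 20]. For inhomogeneous equilibria with bound orbits, linear results such as [8, 9] use a small parameter to exclude undamped modes. The nonlinear results of Chaturvedi and Luk [5] and of Faou, Rousset and Seetohul [6] cover long but finite times.

### 1.1. Informal statement of the main theorem

**Theorem 1 (Rough version).** *Suppose $T_+/m_+\ne T_-/m_-$. For every density and every $g>0$, a small, smooth, localized perturbation of (1.3) that is compatible with (1.2) gives a unique global solution. Its self-consistent field is $O(t^{-2}\log t)$, and $F_\pm$ converge uniformly along the unperturbed bouncing flow.*

**Remark.** The Debye length may be arbitrarily small compared with $L$, although the admissible size of the perturbation depends on their ratio. The perturbation need not be symmetric, neutral, compactly supported, or flat near the grazing set $\{z=u=0\}$.

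**Remark.** We treat Newtonian particles without a magnetic field. The proof uses dispersion along the wall, which a vertical magnetic field would suppress.

### 1.2. Novelties, difficulties, and ideas

We reduce the problem to a Volterra equation and estimate along trajectories, as in [10, 11]. We also use vector fields commuting with the free flow, as in [5, 19]. Four further difficulties arise.

(a) *Embedded eigenvalues.* The bounce frequencies fill a half line. As in [8, 9], an undamped mode must decouple from all resonant orbits. We exclude such modes without smallness by expanding the resonance conditions at high energy. One species gives one relation for every two moments of the electric field. Two species with different thermal speeds force all these moments to vanish.

(b) *Grazing trajectories and slow decay.* The number of bounces per unit time is unbounded, and classical regularity theory assumes flatness near the grazing set [4, 7, 12]. Also, the vertical force decays too slowly for a direct perturbation argument. We adapt the isoenergetic reduction of classical mechanics [1] and take the bounce angle as the independent variable. The reflections disappear, and the motion becomes a short-range perturbation of straight-line motion in the variables $(t,y)$.

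(c) *A nonintegrable response.* The linear response kernel is operator valued and decays like $t^{-1}$. We invert its self-similar part explicitly and the remainder by a Wiener lemma.

(d) *Closing the estimates.* The highest derivatives cannot afford even a logarithmic loss. We cut the source into packets of short duration. A recent packet is close to its free counterpart, and an older one has already mixed.

## 2. Main results

Measure $x$ in units of $L$ and $v$ in units of $(T_\pm/m_\pm)^{1/2}$, and normalize $F_\pm$. Put
$$c_\pm=L^{-1}(T_\pm/m_\pm)^{1/2},\quad q_\pm=e_\pm/T_\pm,\quad a_\pm=L^2e_\pm n_\pm,\quad\kappa_\pm=a_\pm q_\pm>0.$$
Both equilibria become $\mu=(2\pi)^{-3/2}e^{-\mathcal E}$, where $\mathcal E=|v|^2/2+z$. The system becomes
$$\partial_tF_\pm+c_\pm\big(v\cdot\nabla_x-(\mathbf e_3+q_\pm\nabla\phi)\cdot\nabla_v\big)F_\pm=0,\qquad\phi=G\sum_\pm a_\pm\rho[F_\pm-\mu].\tag{2.1}$$
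Here $\rho[h]=\int h\,dv$, and $G$ is the Dirichlet Green operator of $-\Delta$ on $\Omega$. Specular reflection is always understood.

**Notation.** We write $\langle t\rangle=1+t$. The symbol $\partial$ stands for any of $\partial_0=\partial_t$, $\partial_1=\partial_{y_1}$, $\partial_2=\partial_{y_2}$. The weight
$$W_t(y)=\langle t\rangle\big(\langle t\rangle^2+|y|^2\big)^{-3/2}$$
is a multiple of the Poisson kernel. Hence
$$W_s*W_t\lesssim W_{s+t},\quad\int W_s(y-tw)e^{-|w|^2/8}dw\lesssim W_{s+|t|}(y),\quad W_t(y-y')\lesssim\Big(1+\frac{|y'|}{\langle t\rangle}\Big)^3W_t(y).\tag{2.2}$$

For functions of $z$, let $X$ be the space of Lipschitz functions vanishing at $0$. Set
$$\|\varphi\|_X=\sup|\varphi'|,\quad\|\varphi\|_Y=\sup\frac{|\varphi|}{1+z},\quad\|g\|_V=\sup(1+z)^4|g|,\quad\|g\|_*=\|\min(z,1)^{1/2}g\|_V.$$
For functions of $(y,z)$, put $\|\varphi\|_{X,t}=\sup_y\|\varphi(y,\cdot)\|_X/W_t(y)$, and similarly for the other norms. A time-dependent function inside such a norm is evaluated at time $t$.

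**Definition 2.** A *Lagrangian solution* is a solution of (2.1) with the following properties.

- On bounded time intervals, $\nabla\phi$ is bounded and $(1+\mathcal E)^2(F_\pm-\mu)$ is bounded in $L^2$.
- Each $F_\pm$ is constant along a measure-preserving flow of reflected characteristics, almost all of which avoid the grazing set.

Let $\phi_0$ be the potential of the initial data $F_{\pm,0}$. The compatibility conditions needed for a $C^1$ solution are that
$$F_{\pm,0}\quad\text{and}\quad\big(u\partial_z-(1+q_\pm\partial_z\phi_0)\partial_u\big)F_{\pm,0}\quad\text{are even in $u$ at }z=0.\tag{2.3}$$
They hold, for example, if $F_{\pm,0}-\mu e^{-q_\pm\phi_0}$ vanishes near the wall.

**Theorem 3 (Main theorem).** *Let $c_+\neq c_-$, let $\kappa_\pm>0$ be arbitrary, and let $0<\delta\le10^{-3}$. There is $\varepsilon_*>0$ with the following property. Suppose that $F_{\pm,0}\in C^4(\overline\Omega\times\mathbb R^3)$ satisfy (2.3) and*
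$$\sum_{i\le4}|\nabla_{x,v}^i(F_{\pm,0}-\mu)|\le\varepsilon_0(1+|y|)^{-3}e^{-3\mathcal E/4},\qquad\varepsilon_0\le\varepsilon_*.\tag{2.4}$$
*Then (2.1) has a unique global Lagrangian solution. It satisfies*
$$\|\nabla\phi(t)\|_{L^\infty}\lesssim\varepsilon_0\frac{\log(2+t)}{\langle t\rangle^2},\qquad|\partial\partial_z\phi|\lesssim\varepsilon_0\langle t\rangle^{-1+\delta}W_t,\tag{2.5}$$
$$|F_\pm-\mu|\lesssim\varepsilon_0e^{-\mathcal E/2},\qquad|\rho[F_\pm-\mu]|\lesssim\varepsilon_0\langle t\rangle^\delta e^{-z/4}W_t.\tag{2.6}$$
*If $\mathcal Z^0_{\pm,t}$ denotes the reflected flow with $\phi=0$, there are $F_{\pm,\infty}$ such that*
$$\|F_\pm(t)\circ\mathcal Z^0_{\pm,t}-F_{\pm,\infty}\|_{L^\infty}\lesssim\varepsilon_0\langle t\rangle^{-1+2\delta}.\tag{2.7}$$

The proof is completed in Section 5.4. Constants may depend on $c_\pm,q_\pm,a_\pm,\delta$. We use the following elliptic estimates from Appendix A. They are uniform in $t\ge0$ and $0<r\le1$:
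$$\|Gg\|_{X,t}+\|G\nabla g\|_{Y,t}\lesssim\|g\|_{*,t},\tag{2.8}$$
$$\|G\nabla g\|_{X,t}+\|G\nabla^2g\|_{Y,t}\lesssim\log(2/r)\|g\|_{V,t}+r^{1/2}\|\nabla_yg\|_{*,t}.\tag{2.9}$$

## 3. Particle trajectory

### 3.1. Admissible potentials

Fix $\gamma=21/20$. Given $M\ge1$ and $\varepsilon>0$, let $\mathfrak B$ be the set of continuous $\phi$ on $[0,\infty)\times\overline\Omega$ such that $\phi|_{z=0}=0$, $\phi(0)=\phi_0$, and
$$\begin{aligned}\|\phi\|_{X,t}&\le\varepsilon\log(2+t),&\|\partial\phi\|_{X,t}&\le\varepsilon\langle t\rangle^{-1+\delta},\\ \|\partial^2\phi\|_{X,t}&\le\varepsilon\langle t\rangle^{-\gamma+\delta},&\|\partial^3\phi\|_{Y,t}&\le\varepsilon\langle t\rangle^{-\gamma},\end{aligned}\tag{3.1}$$
$$|\Delta\phi|+\langle t\rangle^{1/2}|\partial\Delta\phi|+\langle t\rangle^{-1/2}|z\partial_z\Delta\phi|\le M\varepsilon\langle t\rangle^\delta e^{-z/4}W_t.\tag{3.2}$$

In this section $M\varepsilon$ is small, and the constants are independent of $M$. We treat one species with $c=q=1$. Rescaling $t$ and $\phi$ gives the general case.

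Since $\phi_{zz}=\Delta\phi-\Delta_y\phi$, we have
$$\begin{gathered}|\phi_{zz}|+\langle t\rangle^{1/2}|\partial\phi_{zz}|+\langle t\rangle^{-1/2}|z\phi_{zzz}|\lesssim M\varepsilon\langle t\rangle^\delta(1+z)W_t,\\ z|\phi_{zz}|\lesssim M\varepsilon\langle t\rangle^{-3/2+\delta}.\end{gathered}\tag{3.3}$$
For $z\ge1$, the second bound is the interior gradient estimate for $\phi_z$ on the ball $B(x,z/2)$.

Let $\mathsf D$ be a product of at most two of the operators $\langle t\rangle\partial$ and $z\partial_z$. Using $\phi/z=\int_0^1\phi_z(t,y,sz)\,ds$, we obtain
$$\mathsf D\phi_z,\ \ \mathsf D(\phi/z),\ \ \mathsf D(\langle t\rangle\partial\phi/z)=O\big(M\varepsilon\langle t\rangle^{-\gamma+\delta}(1+z)^2\big),\quad\text{apart from the term }\langle t\rangle^3\partial^3\phi/z.\tag{3.4}$$

### 3.2. The bounce angle as time

Write the transport operator as $T=D+\Theta-\nabla_y\phi\cdot\nabla_w$, where
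$$D=\partial_t+w\cdot\nabla_y,\qquad\Theta=u\partial_z-(1+\phi_z)\partial_u.$$
Define
$$p=(u^2+2z)^{1/2},\qquad\theta=-u/p,\qquad z=p^2b(\theta)/2,\qquad b(\theta)=1-\theta^2.$$
Specular reflection identifies $\theta=1$ with $\theta=-1$, so we extend $b$ with period $2$. Put
$$\xi=(t,y),\qquad U_0=(p^2+2\phi)^{1/2},\qquad U=U_0(1,w)\in\mathbb R^3.$$
For fixed $(\xi,\theta)$, the map $p\mapsto U_0$ is invertible and $U_0\approx p$.

Along a characteristic, $d(U_0^2/2)/dt=D\phi$ and
$$\frac{dt}{d\theta}=\Lambda:=\frac p{1+b\phi_z}=:(1+\alpha)U_0.$$
Thus the characteristics, including all their reflections, solve
$$\frac{d\xi}{d\theta}=(1+\alpha)U,\qquad\frac{dU}{d\theta}=(1+\alpha)U_0^2f,\qquad f=\frac{D\phi}{U_0^2}(1,w)-(0,\nabla_y\phi).\tag{3.5}$$
The right side is locally Lipschitz in all variables and $C^{1,1}$ in $(\xi,U)$. Second derivatives below are weak derivatives. The computations are justified by mollifying this vector field.

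Fix an endpoint $(t,x,v)$ and put $R=(1+\mathcal E)^{1/2}$ there. We write
$$A\lessapprox B\quad\text{if}\quad A\le CR^Ce^{CM\varepsilon R^2}B.$$
Quantities without an argument are evaluated at the endpoint. A superscript $0$ refers to the trajectory with $\phi=0$ and the same endpoint.

**Lemma 4.** *For $0\le t'\le t$,*
$$\Big|\frac{\mathcal E(t')}{\mathcal E}-1\Big|+\frac1R\Big|\log\frac{p(t')}p\Big|+\frac{|w(t')-w|}{R^2}\lesssim\varepsilon\langle t'\rangle^{-2+\delta},$$
$$|y(t')-y^0(t')|+p\,|\theta(t')-\theta^0(t')|\lessapprox\varepsilon\int_{t'}^t\langle s\rangle^{-2+\delta}ds.$$

*Proof.* We have $|\phi|\lesssim\varepsilon\langle t\rangle^{-2+\delta}z$ and $|\partial\phi|\le\varepsilon\langle t\rangle^{-3+\delta}z$. The time derivatives of $\mathcal E+\phi$, $U_0^2/2$ and $w$ are $\partial_t\phi$, $D\phi$ and $-\nabla_y\phi$. Integrating them in this order gives the first line. Integrating $dy/dt=w$ and $d\theta/dt=1/\Lambda$ gives the second. ∎

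In particular, no trajectory reaches the grazing set. This is a version of the velocity lemma of [7] that is uniform in time.

Let $\tau(t')=t'+\text{const}$ satisfy $1\le\ell\le\tau(t')\lesssim\langle t'\rangle$ on an interval $[t_0,t]$. We vary the endpoint at fixed $\theta$, linearly in the coordinates $(\xi,p(1,w))$. There are two kinds of variation, for $a=0,1,2$:

- a *translation* has velocity $(\mathbf e_a,0)$;
- a *boost* has velocity $(\tau(t)\mathbf e_a,p\,\mathbf e_a)$.

They correspond to $\partial_a$ and to the vector fields
$$Z_0=\tau\partial_t+S-w\cdot\nabla_w,\qquad Z_a=\tau\partial_{y_a}+\partial_{w_a}\ \ (a=1,2),\qquad S=2z\partial_z+u\partial_u.$$
Subscripts $\lambda,\lambda'$ denote derivatives of the solution of (3.5) with respect to these variations, at fixed $\theta$.

**Lemma 5.** *At each time $t'\in[t_0,t]$,*
$$|\xi_\lambda|+\langle t'\rangle\frac{|U_\lambda|}{U_0}\lessapprox1\ \text{ for a translation},\qquad\frac{|\xi_\lambda|}{\tau(t')}+\frac{|U_\lambda|}{U_0}\lessapprox1\ \text{ for a boost},$$
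$$\frac{|\xi_{\lambda\lambda'}|}{\tau(t')}+\frac{|U_{\lambda\lambda'}|}{U_0}\lessapprox(1+p^{-2})\Big(1+\frac{\varepsilon\tau(t)^2}{\ell\langle t\rangle^\gamma}\Big).$$
*For two translations the last factor can be omitted.*

*Proof.* **Step 1. The linearized system.** Put $\eta=U_\lambda/U_0=(\eta_0,\eta')$ and $|\eta|_R=R|\eta_0|+|\eta'|$. Then $|w_\lambda|\lesssim|\eta|_R$. By (3.1) and (3.3), at time $t'$,
$$\begin{gathered}|(\log p)_\lambda|\lesssim|\eta_0|+\varepsilon\langle t'\rangle^{-3+\delta}|\xi_\lambda|,\qquad|\alpha_\lambda|\lesssim\varepsilon\langle t'\rangle^{-3+\delta}|\xi_\lambda|+M\varepsilon\langle t'\rangle^{-3/2+\delta}|\eta_0|,\\ |f|_R\lesssim\varepsilon R^2\langle t'\rangle^{-3+\delta},\qquad|f_\lambda|_R\lesssim\varepsilon R^2\langle t'\rangle^{-2-\gamma+\delta}|\xi_\lambda|+\varepsilon R\langle t'\rangle^{-3+\delta}|\eta|_R.\end{gathered}$$
Let a dot denote $\Lambda^{-1}d/d\theta$. Differentiating (3.5) gives
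$$\dot\xi_\lambda=\eta+(1,w)\frac{\alpha_\lambda}{1+\alpha},\qquad\dot\eta=f_\lambda+f\,(\log\Lambda U_0)_\lambda-f_0\eta.$$
Therefore
$$|\dot\xi_\lambda-\eta|+\langle t'\rangle|\dot\eta|_R\lesssim M\varepsilon R^2\langle t'\rangle^{-\gamma+\delta}\big(|\xi_\lambda|/\langle t'\rangle+|\eta|_R\big).$$
The coefficient is integrable in time. Add forcing terms $g_1,g_2$ to the two equations, and set $N=|\xi_\lambda-\tau\eta|+\ell'|\eta|_R$, where $1\le\ell'\le\tau(t')$ is a constant. Gronwall's inequality on $[t',t]$ gives
$$N(t')\lessapprox N(t)+\int_{t'}^t\big(|g_1|+\tau|g_2|\big).\tag{3.6}$$

**Step 2. First derivatives.** At the endpoint, $U=(1+2\phi/p^2)^{1/2}\,p(1,w)$. For a boost this gives $|\eta-\mathbf e_a|\lessapprox\langle t\rangle^{-2+\delta}$, so (3.6) with $\ell'=1$ yields $N\lessapprox1$. For a translation, $|\eta|\lessapprox\langle t\rangle^{-3+\delta}$ at the endpoint. In this case use (3.6) with $\tau=\langle\cdot\rangle$ and $\ell'=\langle t'\rangle$.

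**Step 3. Second derivatives.** The pair $(\xi_{\lambda\lambda'},U_{\lambda\lambda'}/U_0)$ solves the same linear system. Its forcing terms are the Hessians
$$g_1=\Lambda^{-1}\nabla^2_{\xi,U}(\alpha U),\qquad g_2=(\Lambda U_0)^{-1}\nabla^2_{\xi,U}\big((1+\alpha)U_0^2f\big),$$
evaluated on the two first variations. The free term $U$ in (3.5) is linear and contributes nothing.

By implicit differentiation, the first two derivatives of $\log p$ along $\langle t\rangle\partial$ and $U_0\partial_{U_0}$ are $\lessapprox1$. Hence (3.4), Step 2 and the bound on $\partial^3\phi$ give
$$|g_1|+\langle t'\rangle|g_2|\lessapprox\langle t'\rangle^{-\gamma+\delta}+\varepsilon(1+p^{-2})\langle t'\rangle^{-1-\gamma}|\xi_\lambda||\xi_{\lambda'}|.$$
At the endpoint, $\xi_{\lambda\lambda'}=0$ and $|U_{\lambda\lambda'}|/U_0\lessapprox\langle t\rangle^{-\gamma+\delta}$. Now use (3.6) with $\ell'=\ell$, together with
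$$\int_{t_0}^t\tau(t')^3\langle t'\rangle^{-2-\gamma}dt'\lesssim\tau(t)^2\langle t\rangle^{-\gamma}.$$
For two translations $|\xi_\lambda||\xi_{\lambda'}|\lessapprox1$, so the time integral in (3.6) is $\lessapprox1+p^{-2}$. ∎

### 3.3. Packets

Let $s\ge0$, $\ell=\langle s\rangle^{1/50}$ and $\tau=t-s+2\ell$. A *packet of mass $m$ born at time $s$* is the solution of
$$Th=\sigma:=\mu\,\psi(t,x),\qquad h(0)=0,$$
where $\psi$ is supported in $|t-s|\le\ell$ and
$$|\psi|+|\psi_z|+\ell|\partial\psi|\le\frac m\ell e^{z/10}W_s,\tag{3.7}$$
$$\ell^2|\partial^2\psi|+\ell|\partial\psi_z|+\langle s\rangle^{-1/2}|\psi_{zz}|\le\frac m\ell e^{z/10}W_s.\tag{3.8}$$
Its *free counterpart* $h^0$ solves the same problem with $\phi=0$ in $T$.

The *initial packet* solves $Th=0$ with datum $h_0=F_0-\mu e^{-\phi_0}$. For it we take $s=0$ and $m=\varepsilon_0$. By (2.4) and (2.8), $h_0$ and its first two derivatives are $O(\varepsilon_0W_0e^{-3\mathcal E/4})$.

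For $t\ge\max(0,s-\ell)$, set
$$\mathfrak w=m\,W_s\big(y-(t-s)w\big)e^{-\mathcal E/2},\qquad\Gamma=\langle t\rangle^{1/2}+\frac{\varepsilon\tau^2}{\ell\langle t\rangle^\gamma},\qquad d=\frac{\varepsilon\tau}{\langle s\rangle^{1-\delta}\langle t\rangle}.$$

**Proposition 6.** *Every packet satisfies*
$$|h|+|\partial h|+|Zh|\lesssim\mathfrak w,\tag{3.9}$$
$$|\partial^2h|\lesssim(1+p^{-2})\mathfrak w,\qquad|\partial Zh|+|Z^2h|\lesssim(1+p^{-2})\Gamma\mathfrak w.\tag{3.10}$$
*For a packet with a source, $h^0$ satisfies the same bounds with $\Gamma=\langle t\rangle^{1/2}$, and*
$$|h-h^0|\lesssim d\,\mathfrak w.\tag{3.11}$$
*Estimate (3.9) does not use (3.8).*

*Proof.* **Step 1. The source integral.** Write $h=\int\Lambda\sigma\,d\theta$ along (3.5). On the support of $\psi$, Lemma 4 and (2.2) give
$$(\mu e^{z/10}W_s)(t')\lessapprox e^{-3\mathcal E/4}W_s\big(y-(t-s)w\big).$$
Thus $\mathfrak w$ absorbs all factors hidden in $\lessapprox$. On the same support, $\tau(t')\le3\ell$.

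Differentiate under the integral and use Lemma 5, (3.4), (3.7) and (3.8). This gives (3.9) and (3.10). The term containing $\psi_{zz}$ costs $\langle s\rangle^{1/2}$, but for two translations it comes with a factor $\langle s\rangle^{-2}$. Compositions of the vector fields differ from the corresponding second variations only by first-order terms.

**Step 2. The endpoint $t'=0$.** If $s\le\ell$, the angle $\theta_0(\lambda)$ at which $t'=0$ also contributes. Express $h_0$ in the variables $(y,U,\theta)$. Then $\partial_\theta h_0=\Lambda\Theta h_0$. Since $\Theta(\mu e^{-\phi_0})=0$ at $t=0$, condition (2.3) makes this function $C^{1,1}$ across $\theta=\pm1$.

We have $h=\mathfrak h(\theta_0(\lambda),\lambda)$. Here $\mathfrak h(\theta,\lambda)$ is either $h_0(y(\theta),U(\theta),\theta)$ or the source integral with lower limit $\theta$. By (3.5) and (3.3),
$$|\mathfrak h_\theta|+|\mathfrak h_{\theta\theta}|+|\mathfrak h_{\theta\lambda}|\lessapprox p\,m\,W_0(y-tw)e^{-3\mathcal E/4},\qquad|t'_{\theta\theta}|+|t'_{\theta\lambda}|\lessapprox p.$$
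Since $t'_\theta=\Lambda$, implicit differentiation gives
$$|\partial_\lambda\theta_0|\lessapprox p^{-1},\qquad|\partial_\lambda\partial_{\lambda'}\theta_0|\lessapprox p^{-1}\big(|\xi_{\lambda\lambda'}|+p^{-1}\big).$$
By the chain rule, the extra terms obey (3.9) and (3.10).

**Step 3. Comparison.** On the support of $\psi$, Lemma 4 shows that $y,z,\mathcal E$ differ on the two trajectories by
$$\lessapprox\varepsilon\langle s\rangle^{-2+\delta}\min(\tau,\langle s\rangle)\lesssim d.$$
Here we used $z=p^2b(\theta)/2$. Now (3.11) follows from the Lipschitz bound (3.7). ∎

**Proposition 7.** *For a packet with density $\rho=\rho[h]$,*
$$|\rho|+\tau^{1/2}|\partial\rho|+\tau^{-1/2}|z\partial_z\rho|\lesssim m\,e^{-z/4}W_t,\tag{3.12}$$
$$\|G\rho\|_{X,t}+\tau\|\partial G\rho\|_{X,t}\lesssim m,\qquad\|\partial^2G\rho\|_{X,t}+\|\partial^3G\rho\|_{Y,t}\lesssim m\Gamma\tau^{-2}.\tag{3.13}$$
*The same holds for $h^0$, with $\Gamma=\langle t\rangle^{1/2}$. Estimate (3.12) does not use (3.8). For a packet with a source, $Q=G\rho[h-h^0]$ satisfies*
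$$\|Q\|_{X,t}\lesssim md,\qquad\|\partial^2Q\|_{X,t}+\|\partial^3Q\|_{Y,t}\lesssim m\,d^{12/25}.\tag{3.14}$$

*Proof.* By (2.2), polynomial moments of $\mathfrak w$ are $O(me^{-z/4}W_t)$. A factor $p^{-2}$ costs $z^{-1/2}$, which the norm $\|\cdot\|_*$ allows.

Put $A=2z\partial_z+1$, $A_0=A$ and $A_1=A_2=0$. Integration in $v$ gives
$$\rho[Z_ah]=\mathsf Z_a\rho,\qquad\mathsf Z_a=\tau\partial_a+A_a.\tag{3.15}$$

**Step 1. Proof of (3.12).** By (3.9) and the equation $Th=\sigma$, the functions
$$\tau^{-1}\nabla_wh,\qquad\tau^{-1}Sh,\qquad(\tau D+S)h,\qquad\Theta h$$
are bounded by $\mathfrak w$ times a polynomial in $(z,v)$. We also have
$$uS-2z\Theta=\big(u^2+2z(1+\phi_z)\big)\partial_u.\tag{3.16}$$
Therefore
$$\tau Dh=(\tau D+S)h-\frac{2z}u\Theta h-\frac{u^2+2z(1+\phi_z)}u\,\partial_uh.$$
Integrate this over $|u|>\tau^{-1/2}$, by parts in the last term. Use (3.9) on $|u|\le\tau^{-1/2}$. The result is $|\rho[Dh]|\lesssim m\tau^{-1/2}e^{-z/4}W_t$.

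Moments of $\nabla_yh$ gain a factor $\tau^{-1}$, because $\tau\partial_{y_a}=Z_a-\partial_{w_a}$. This bounds $\partial\rho$. Then (3.15) bounds $z\partial_z\rho$.

**Step 2. Proof of (3.13).** The first estimate follows from (3.15), (2.8) and (2.9) with $r=1$. For the second, use
$$(\tau\partial_a)(\tau\partial_b)\rho=\mathsf Z_a\mathsf Z_b\rho-A_a\mathsf Z_b\rho-A_b\tau\partial_a\rho.$$
The first term is $O(m\Gamma)$ in $\|\cdot\|_{*,t}$. For $g=\mathsf Z_b\rho$ or $g=\tau\partial_a\rho$, Step 1 and (3.10) give
$$\|(1+z)g\|_{V,t}+\|(1+z)\nabla_yg\|_{*,t}\lesssim m\Gamma.$$
Here we used $\tau\partial_{y_i}\partial_a\rho=\rho[Z_i\partial_ah]$. Thus (2.8) and (2.9) bound $\partial^2G\rho$ in $X$, and (2.8) bounds $\nabla_y\partial^2G\rho$ in $Y$.

For three time derivatives, write
$$\partial_t(\tau\partial_t)^2\rho=\partial_t\mathsf Z_0^2\rho-2A\partial_t\mathsf Z_0\rho+A^2\partial_t\rho.$$
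The last two terms are handled by (2.8) and (2.9), respectively. For the first, the continuity equation gives
$$\partial_t\mathsf Z_0^2\rho=-\nabla_y\cdot(\mathsf Z_0+1)^2\rho[wh]-\partial_z(\mathsf Z_0-1)^2\rho[uh]+(\mathsf Z_0+1)^2\rho[\sigma].$$
The expressions under the divergence are moments of $Z_0^ih$ with $i\le2$. Hence (2.8), (3.8) and (3.10) apply.

**Step 3. Proof of (3.14).** Put $\tilde h=h-h^0$. The first bound follows from (3.11). Taylor's formula with step $d^{1/2}\min(p,1)$, combined with (3.9)–(3.11), gives
$$|\partial\tilde h|\lesssim(1+|w|)^3\min\big(1,d^{1/2}(1+p^{-1})\big)\mathfrak w.$$
So every polynomial moment $g$ of $\partial\tilde h$ satisfies
$$\|g\|_{V,t}\lesssim md^{1/2}\log(2/d),\qquad\|\nabla_yg\|_{*,t}\lesssim m.$$
The balance laws are
$$\partial_t\rho[\tilde h]=-\nabla\cdot\rho[v\tilde h],\qquad\partial_t\rho[v\tilde h]=-\nabla\cdot\rho[v\otimes v\,\tilde h]-\mathbf e_3\rho[\tilde h]-\nabla\phi\,\rho[h].$$
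They express $\partial^2Q$ as a sum of terms $G\nabla g$. They express $\partial^3Q$ as a sum of terms $G\nabla^2g$, $G\nabla g$ and $G\nabla\cdot\partial_t(\nabla\phi\,\rho[h])$. By (2.8), the last has $\|\cdot\|_{Y,t}$ norm $O(\varepsilon\langle t\rangle^{-2+\delta}m)=O(md)$. Apply (2.9) with $r=d$ to the others. ∎

## 4. The linearized problem

The free solution with datum $\mu\psi(x)$ has density $K(t)\psi=H_t*_yK_0(t)\psi$. Here $\widehat H_t(k)=e^{-t^2|k|^2/2}$ and
$$K_0(t)\varphi(z)=\int\mu_1\,\varphi\big(p^2b(\theta-t/p)/2\big)\,du,\qquad\mu_1=(2\pi)^{-1/2}e^{-p^2/2}.$$
Linearizing (2.1) gives the Volterra equation
$$\chi=g+\mathcal K*\chi,\qquad\mathcal K(t)=G\sum_\pm\kappa_\pm\,\partial_t\big[K(c_\pm t)\big].\tag{4.1}$$
We regard $\mathcal K(t,y)$ as a kernel supported in $t\ge0$, with values in the bounded operators on $X$. From now on $*$ denotes convolution in $(t,y)$, and $I$ is its identity.

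### 4.1. The response kernel

**Lemma 8.** *There are operators $P,J_1(t),J_2(t),J_3(t)$ such that*
$$\partial_tK_0=-\partial_zJ_1,\qquad K_0=P+\partial_zJ_2,\qquad\partial_tJ_1=-\partial_zJ_3,$$
$$|J_i(t)\varphi(z)|\lesssim\langle t\rangle^{-4/3}e^{-z/4}\|\varphi\|_X.$$
*The operators $K_0,P,\partial_tK_0,\partial_tJ_i$ are uniformly bounded from $X$ to $V$.*

*Proof.* Let $P\varphi=\int\mu_1\varphi_{\rm av}(p)\,du$, where $\varphi_{\rm av}$ is the average over $\theta$. Since $\varphi(z)=\int\varphi'(z')\mathbf 1_{z>z'}dz'$, we first consider $\mathbf 1_{z>z'}$.

Put $\omega=1/p$ and $A=(1-2z'\omega^2)_+^{1/2}$. Let $\mathsf s$ be the $2$-periodic function equal to $(1-\theta)/2$ on $(0,2)$. A subscript $1$ denotes the periodic primitive of mean zero. The oscillating part of the transported function is
$$f=\mu_1\big[\mathsf s(\theta-t\omega+A)-\mathsf s(\theta-t\omega-A)\big].$$
Let $f_1$ be the same expression with $p\,\mathsf s_1$ in place of $\mathsf s$. Both solve the free equation, and $\partial_tf_1=-f$. The three identities follow from the moment equations, with
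$$J_1=\int uf\,du,\qquad J_2=\int uf_1\,du,\qquad J_3=J_2+\int u^2f\,du.$$
The uniform bounds, and the case $t\le2$, follow directly from the formula for $K_0$ and its analogues.

Put $B=(1-2z\omega^2)^{1/2}$, $z_*=\max(z,z')$ and $\omega_*=(2z_*)^{-1/2}$. At height $z$ we have $\theta=\pm B$ and $|u\,du|=\omega^{-3}d\omega$. Each integral above therefore has the form
$$\sum_{\iota,\iota'=\pm1}\iota\int_0^{\omega_*}\mathsf m\,\tilde{\mathsf s}(-t\omega+C)\,d\omega,\qquad C=\iota A+\iota'B.$$
Here $\tilde{\mathsf s}\in\{\mathsf s,\mathsf s_1\}$, and $\mathsf m$ is $\iota'$ or $B$ times a constant multiple of $\omega^{-l}e^{-1/(2\omega^2)}$, with $l\in\{3,4\}$. All bounds below carry a factor $e^{-z_*/2}$, which we omit.

Let $\omega_1=(1-t^{-4/3})\omega_*$. The interval $[\omega_1,\omega_*]$ contributes $O(t^{-4/3})$. On $[0,\omega_1]$, with all periodic functions evaluated at $-t\omega+C$,
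$$\int\mathsf m\,\tilde{\mathsf s}=-\frac1t\,\mathsf m\,\tilde{\mathsf s}_1\Big|_{\omega_1}+\frac1t\int\big(\mathsf m'\tilde{\mathsf s}_1+\mathsf mC'\tilde{\mathsf s}\big).$$
At $\omega_1$, one of $A,B$ is $O(t^{-2/3})$. Either $\mathsf m$ contains this small factor, or the sum over its sign is a difference of values of the Lipschitz function $\tilde{\mathsf s}_1$. So the boundary terms sum to $O(t^{-5/3})$.

Apply the same identity to the two remaining integrals. The functions $A',B'$ are monotone, have $L^1$ norm at most $1$, and are $O(\omega_*^{-1}t^{2/3})$. Hence these terms are $O(t^{-2}t^{2/3})$. Integration in $z'$ finishes the proof. ∎

Let $\mathcal A_\beta$ be the class of operator-valued kernels supported in $t\ge0$ such that
$$\int_{|t'-t|+|y'-y|\le1}\|A(t',y')\|\,dt'dy'\lesssim\langle t\rangle^{-\beta}W_t(y).$$
The operators act on $X$ unless stated otherwise. For $\beta>1$, (2.2) shows that $\mathcal A_\beta$ is a convolution algebra. It preserves the bound $\|g\|_{X,t}\lesssim\langle t\rangle^{-\beta'}$ whenever $0\le\beta'\le\beta$.

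Let $G_0=\int G(y)\,dy$, so that $(G_0g)'=\int_z^\infty g$. Define
$$\mathsf a(s)=\frac d{ds}\sum_\pm\kappa_\pm e^{-c_\pm^2s^2/2},\qquad\widehat{\mathfrak a}(t,k)=e^{-t|k|^2}|k|\,\mathsf a(t|k|),$$
$$\mathsf M=1+(\kappa_++\kappa_-)G_0(e^{-z}-P),\qquad\mathcal K_0=(1-\mathsf M)I+\mathfrak a\,G_0P.$$

**Lemma 9.** *The kernel $\mathcal K-\mathcal K_0$ belongs to $(\mathsf M-1)I+\mathcal A_{4/3}$ and has total integral zero. Moreover, $\partial\mathcal K\in\mathcal A_{4/3}$ as a kernel from $X$ to $Y$.*

*Proof.* It suffices to treat one species with $c=\kappa=1$.

For $t\le1$, the functions $\partial H_t$ and $\partial\partial_tH_t$ are, respectively, sums of first and second $y$-derivatives of Schwartz functions rescaled as $t^{-2}\mathcal S(y/t)$. Split $G(y)$ smoothly at $|y|\approx t$, and move these derivatives onto its outer part. By (A.1), the local $L^1_y$ norms of $\mathcal K$ and $\partial\mathcal K$ are $O(\log(2/t)W_0)$. Since $\partial_tK(0)=0$, no mass at $t=0$ appears in $\partial_t\mathcal K$.

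For $t\ge1$,
$$\mathcal K=G(\partial_tH_t\,P)+G\partial_z(\partial_tH_t\,J_2-H_tJ_1).$$
The second term is $O(t^{-4/3}W_t)$ by (2.9). In the first, replacing $G$ by $G_0$ costs $O(t^{-2}\log(2+t)W_t)$. This follows from (A.1), using the mean value theorem for $|y'|\le t$ and (2.2) for $|y'|>t$. Inserting $e^{t\Delta_y}$ costs $O(t^{-2}W_t)$.

The bound on $\partial\mathcal K$ follows from (2.8), (2.9) and
$$\nabla_y\mathcal K=G(\nabla_y\partial_tH_t\,K_0)-G\partial_z(\nabla_yH_t\,J_1),$$
$$\partial_t\mathcal K=G(\partial_t^2H_t\,K_0)-2G\partial_z(\partial_tH_t\,J_1)+G\partial_z^2(H_tJ_3).$$
Finally, $\int\mathfrak a\,dy=0$ and $\int_0^\infty\!\int\mathcal K\,dy\,dt=G_0(P-e^{-z})$. ∎

### 4.2. Absence of undamped modes

A tilde denotes the Laplace transform in time, combined with the Fourier transform in $y$ when that variable is present.

**Proposition 10.** *For $\operatorname{Re}\lambda\ge0$ and $k\in\mathbb R^2$, the operators*
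$$\mathsf M,\qquad\mathsf M-\tilde{\mathsf a}(\lambda)G_0P,\qquad1-\widetilde{\mathcal K}(\lambda,k)$$
*are invertible on $X$.*

*Proof.* By the Arzelà–Ascoli theorem, $\widehat G(k):V\to X$ is compact. The Laplace integrals converge in operator norm. So it suffices to prove injectivity.

**Step 1. A sign property.** Let $\mathcal C(t)=\int\cos(\omega t)\,d\nu(\omega)$, where $\nu\ge0$ is finite and even, and suppose $\mathcal C'\in L^1$. Fourier inversion shows that $\nu$ has a continuous density away from $0$. We claim that
$$\int_0^\infty e^{-\lambda t}\mathcal C'(t)\,dt>0\tag{4.2}$$
forces $\lambda=i\omega_0$, where $\omega_0\ne0$ is a zero of this density.

If $\operatorname{Re}\lambda>0$, the integral equals $-\int\omega^2(\lambda^2+\omega^2)^{-1}d\nu$, which is nonpositive whenever it is real. If $\lambda=0$, it equals $\mathcal C(\infty)-\mathcal C(0)\le0$. If $\lambda=i\omega_0$, its imaginary part is $\pi\omega_0$ times the density at $\omega_0$. This proves the claim.

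**Step 2. Reduction to $k=0$.** For $\varphi\in X\setminus\{0\}$, put
$$\varphi_n(p)=\frac12\int_{-1}^1\varphi\big(p^2b(\theta)/2\big)e^{-i\pi n\theta}d\theta.$$
Since $dz\,du=p^2dp\,d\theta$,
$$C(t):=\int K_0(t)\varphi\,\bar\varphi\,dz=2\sum_{n\in\mathbb Z}\int_0^\infty\mu_1p^2|\varphi_n(p)|^2\cos(\pi nt/p)\,dp.\tag{4.3}$$
If $\mathsf M\varphi=\zeta G_0P\varphi$ for a scalar $\zeta$, then
$$\|\varphi'\|_2^2+(\kappa_++\kappa_-)\big(C(0)-C(\infty)\big)=\zeta\,C(\infty).$$
Hence $\zeta>0$. This excludes $\zeta=0$. By Step 1, applied to a sum of Gaussians, it also excludes $\zeta=\tilde{\mathsf a}(\lambda)$.

Now suppose $\varphi=\widetilde{\mathcal K}(\lambda,k)\varphi$. Then
$$\|\varphi'\|_2^2+|k|^2\|\varphi\|_2^2=\int_0^\infty e^{-\lambda t}\mathcal C'(t)\,dt,\qquad\mathcal C(t)=\sum_\pm\kappa_\pm e^{-c_\pm^2t^2|k|^2/2}C(c_\pm t),$$
where the second term on the left is absent if $k=0$. If $k\ne0$, the Gaussian factors make the density of $\nu$ strictly positive, which contradicts Step 1.

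So $k=0$ and $\lambda=i\omega_0$. By Lemma 8, $|\varphi'|\lesssim e^{-z/4}$. By (4.3), the density of $\nu$ is almost everywhere a sum of continuous nonnegative terms. Each must vanish at $|\omega_0|$. Thus, with $\beta_\pm=|\omega_0|/c_\pm$,
$$\varphi_n(\pi n/\beta_\pm)=0\qquad\text{for all }n\ge1.\tag{4.4}$$

**Step 3. High-energy expansion.** Let $\beta\in\{\beta_+,\beta_-\}$. Integration by parts turns (4.4) into
$$\int_0^{p^2/2}\varphi'(z)\sin\Big(\beta\big(p-\sqrt{p^2-2z}\big)\Big)\,dz=0,\qquad p=\pi n/\beta.$$
Since $\varphi'$ decays exponentially, the left side has an asymptotic expansion in odd powers of $1/p$. Every coefficient must vanish.

Put $M_l=\int z^l\varphi'\,dz$, and use $p-\sqrt{p^2-2z}=z/p+z^2/(2p^3)+\cdots$. The coefficient of $p^{-1}$ gives $M_1=0$. For $l\ge1$, the coefficient of $p^{-2l-1}$ is
$$\frac{(-1)^l\beta^{2l+1}}{(2l+1)!}M_{2l+1}+\frac{(-1)^{l-1}\beta^{2l-1}}{2\,(2l-2)!}M_{2l}+\big(\text{a combination of }M_1,\dots,M_{2l-1}\big).$$
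It vanishes for two different values of $\beta^2$, because $c_+\ne c_-$. By induction, $M_l=0$ for all $l\ge1$.

The Fourier transform of $z\varphi'\mathbf 1_{z>0}$ is analytic near the real line and vanishes to infinite order at $0$. Hence $\varphi=0$, a contradiction. ∎

### 4.3. The resolvent

We use the operator-valued Wiener theorem of Bochner and Phillips [3]. Let $\mathfrak E$ be a unital Banach algebra and $A\in L^1(\mathbb R^3;\mathfrak E)$. If $1+\widehat A$ is invertible at every point, then $I+A$ has a convolution inverse in $I+L^1$.

**Lemma 11.** *Let $A\in\mathcal A_{5/4}$, and suppose $1+\widetilde A(\lambda,k)$ is invertible for all $\operatorname{Re}\lambda\ge0$ and $k$. Then $(I+A)^{-1}\in I+\mathcal A_{5/4}$.*

*Proof.* The $L^1$ inverse is supported in $t\ge0$, since its transform is bounded and holomorphic in $\operatorname{Re}\lambda>0$. Approximating it, we find a continuous compactly supported $B$ with
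$$(I+B)*(I+A)=I-N,\qquad N\in\mathcal A_{5/4},\qquad\|N\|_{L^1}\le\tfrac12.$$
It remains to sum $N^{*n}$ in $\mathcal A_{5/4}$.

Suppose $n$ points $(t_i,y_i)$ have their sum within distance $1$ of $(t,y)$. Some index $i$ satisfies $\langle t_i\rangle+|y_i|\gtrsim(\langle t\rangle+|y|)/n$, and hence $W_{t_i}(y_i)\lesssim n^3W_t(y)$. Some index $j$ satisfies $\langle t_j\rangle\gtrsim\langle t\rangle/n$.

Fix all the other points. If $i=j$, the remaining integral is $O(n^5\langle t\rangle^{-5/4}W_t(y))$. If $i\ne j$, the same bound follows by summing $\langle t_i\rangle^{-5/4}$ over unit time intervals and integrating in $y_j$. Thus $\|N^{*n}\|_{\mathcal A_{5/4}}\lesssim n^72^{-n}$. ∎

**Proposition 12.** *Suppose $g(0)=\partial_tg(0)=0$ and*
$$\|g\|_{X,t}+\langle t\rangle^{1-0.99\delta}\|\partial g\|_{X,t}+\langle t\rangle^\gamma\big(\|\partial^2g\|_{X,t}+\|\partial^3g\|_{Y,t}\big)\le1.\tag{4.5}$$
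*Then the unique solution of (4.1) satisfies (3.1), with a constant $C$ in place of $\varepsilon$.*

*Proof.* **Step 1. The self-similar part.** Put $B=\mathsf M^{-1}G_0P$, and solve
$$\mathsf r(s)=\mathsf a(s)B+\int_0^s\mathsf a(s-s')B\,\mathsf r(s')\,ds'.$$
The Laplace transform of $\mathsf r$ is $(1-\tilde{\mathsf a}B)^{-1}-1$. By Proposition 10, it is smooth on the closed right half plane, and all its derivatives are $O(|\lambda|^{-2})$. Hence $\mathsf r$ decays faster than every power. Differentiating the equation gives the same for its derivatives.

The Neumann series shows that $\mathsf r$ is odd and entire, as $\mathsf a$ is. So $|k|\mathsf r(|k|)$ is a Schwartz function on $\mathbb R^2$. Define $\widehat{\mathcal R}(t,k)=e^{-t|k|^2}|k|\mathsf r(t|k|)$. Then
$$(I-\mathcal K_0)^{-1}=(I+\mathcal R)\mathsf M^{-1},\qquad\mathcal R\in\mathcal A_1,\qquad\|\partial^i\mathcal R\|\lesssim t^{-1-i}W_t\quad(t\ge1).\tag{4.6}$$
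For $t\le1$ we used that $\widehat{\mathcal R}$ is the product of $t|k|^2e^{-t|k|^2}$ and $\mathsf r(t|k|)/(t|k|)$, both rescaled Schwartz functions.

**Step 2. Cancellation.** Let $E$ be the sum of an operator times $I$ and a kernel in $\mathcal A_{4/3}$, with total integral zero. We claim that $E*\mathcal R\in\mathcal A_{5/4}$.

For $t\ge4$, write
$$E*\mathcal R(t,y)=\int E(t',y')\big[\mathcal R(t-t',y-y')-\mathcal R(t,y)\big]\,dt'dy'.$$
The region $t'+|y'|\le t/2$ contributes $O(t^{-2}t^{2/3}\log t\,W_t)$, by (4.6). Its complement has $\|E\|$-mass $O(t^{-1/3})$, which handles the term $\mathcal R(t,y)$.

For the other term, the region $t'>t/4$ contributes $O(t^{-4/3}\log t\,W_t)$ in the local $L^1$ sense. If $t'\le t/4<|y'|$, then $W_{t'}(y')\lesssim\langle t'\rangle t^{-1}W_t(y')$, and the contribution is $O(t^{-4/3}W_t)$. The claim follows.

**Step 3. Inversion.** By Lemma 9 and Step 2,
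$$(I-\mathcal K)*(I-\mathcal K_0)^{-1}\in\mathsf M^{-1}I+\mathcal A_{5/4}.$$
Its transform is invertible by Proposition 10. Lemma 11 now shows that $I-\mathcal K$ has a two-sided inverse, and
$$\chi=g_1+\mathcal R*g_1,\qquad g_1=g+A*g,\qquad A\in\mathcal A_{5/4}.$$
Since $g(0)=\partial_tg(0)=0$, two derivatives commute with these convolutions. One may use difference quotients to stay within Bochner integration. Thus $g_1$ obeys the three $X$-bounds in (4.5).

Convolution with $\mathcal R$ costs a logarithm in the first two bounds. For $\partial^2\chi$ at a large time $t$, split $\mathcal R$ smoothly between the times $t/4$ and $t/2$. For the early part put both derivatives on $g_1$. For the late part put one derivative on $\mathcal R$. This gives $O(t^{-\gamma}\log t+t^{-2+\delta})$.

**Step 4. Third derivatives.** Choose $\mathcal J\in C_c^\infty((0,1)\times\mathbb R^2)$ with integral $1$. Equation (4.1) gives
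$$\chi-g=\mathcal J*(\chi-g)+\mathcal K*(I-\mathcal J)*\chi.$$
Consequently,
$$\partial^3(\chi-g)=\partial\mathcal J*\partial^2(g_1-g)+(\partial\mathcal J*\mathcal R)*\partial^2g_1+\partial\mathcal K*\big[(I-\mathcal J)+(I-\mathcal J)*\mathcal R\big]*\partial^2g_1.$$
Step 2 applies to $\partial\mathcal J$ and to $I-\mathcal J$. Together with Lemma 9, this gives $\|\partial^3\chi\|_{Y,t}\lesssim\langle t\rangle^{-\gamma}$, without a logarithm. ∎

## 5. Dynamic solutions

### 5.1. Construction

Let $\phi_1=-G\nabla\cdot\sum_\pm a_\pm c_\pm\rho[vF_{\pm,0}]$. Let $\phi^{\rm ref}$ be $\phi_0+t\phi_1$ times a smooth cutoff that equals $1$ near $t=0$ and vanishes for $t\ge1$. By (2.4) and (2.8), $\phi^{\rm ref}\in\mathfrak B$ if $\varepsilon\ge C\varepsilon_0$.

For $\phi\in\mathfrak B$, let $F^\phi_\pm$ be the initial data transported by the flow of $\phi$. Put
$$\mathcal V[\phi]=G\sum_\pm a_\pm\rho[F^\phi_\pm-\mu],\qquad g[\phi]=\mathcal V[\phi]-\phi^{\rm ref}-\mathcal K*(\phi-\phi^{\rm ref}).$$
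The continuity equation and $\partial_tK(0)=0$ give $g(0)=\partial_tg(0)=0$.

Define $\mathcal T\phi=\phi^{\rm ref}+\chi$, where $\chi$ solves (4.1) with $g=g[\phi]$. Then
$$\mathcal T\phi=\mathcal V[\phi]+\mathcal K*(\mathcal T\phi-\phi).\tag{5.1}$$
So a fixed point of $\mathcal T$ solves (2.1).

Put $\Phi_\pm=1-e^{-q_\pm\phi}$ and $h_\pm=F^\phi_\pm-\mu e^{-q_\pm\phi}$. The function $h_\pm$ solves the transport equation with source $\mu\,\partial_t\Phi_\pm$.

Let $s_0=0$, $\ell_j=\langle s_j\rangle^{1/50}$ and $s_{j+1}=s_j+\ell_j$. Choose a partition of unity $\zeta_j$ on $[0,\infty)$, supported in $|t-s_j|\le\ell_j$, with $|\zeta_j^{(i)}|\lesssim\ell_j^{-i}$. This decomposes
$$h_\pm=h^{\rm in}_\pm+\sum_jh_{\pm,j}$$
into the initial packet and packets with $\psi=\zeta_j\partial_t\Phi_\pm$. By (3.1) and (3.3), their masses are
$$m_j\lesssim\varepsilon\ell_j\langle s_j\rangle^{-1+\delta}.\tag{5.2}$$
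Here we used $\ell_j^2\le\langle s_j\rangle^{\gamma-1}$. The constant in (5.2) is independent of $M$ if only (3.7) is required.

Finally, define
$$\mathcal L_\pm\Psi=\int_0^tK\big(c_\pm(t-s)\big)\partial_s\Psi(s)\,ds-e^{-z}\Psi.$$
If $\Psi(0)=0$, then $\mathcal K*\Psi=G\sum_\pm\kappa_\pm\mathcal L_\pm\Psi$. Therefore
$$g[\phi]=\sum_\pm a_\pm\Big(G\rho[h^{\rm in}_\pm]+G\mathcal L_\pm\Psi_\pm+\sum_jQ_{\pm,j}\Big)-\phi^{\rm ref},\tag{5.3}$$
where $\Psi_\pm=\Phi_\pm-q_\pm\phi+q_\pm\phi^{\rm ref}$ and $Q_{\pm,j}=G\rho[h_{\pm,j}-h^0_{\pm,j}]$.

### 5.2. A priori estimate

**Lemma 13.** *There is $M$ with the following property. If $\varepsilon$ is small, $\varepsilon_0\le\varepsilon$, $\phi\in\mathfrak B$, and $\mathcal T\phi$ satisfies (3.1), then $\mathcal T\phi$ satisfies (3.2).*

*Proof.* By (5.1),
$$-\Delta\mathcal T\phi=\sum_\pm a_\pm\big(\rho[h_\pm]-e^{-z}\Phi_\pm\big)+\sum_\pm\kappa_\pm\mathcal L_\pm(\mathcal T\phi-\phi).$$
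The local terms are bounded directly by (3.1). The others are densities of packets or of free counterparts. These satisfy (3.7) with masses (5.2), uniformly in $M$. Apply (3.12) and the elementary bounds
$$\sum_{s_j-\ell_j\le t}m_j\tau_j^{\,\beta}\lesssim\varepsilon\langle t\rangle^{\beta+\delta},\qquad\beta\in\{-\tfrac12,0,\tfrac12\}.$$
The resulting constant is independent of $M$. Take $M$ larger than it. ∎

From now on $M$ is fixed.

**Proposition 14.** *For $\phi\in\mathfrak B$ and $g=g[\phi]$, the left side of (4.5) is $O(\varepsilon_0+\varepsilon^{1+\delta/10})$.*

*Proof.* **Step 1. The first terms in (5.3).** By (3.13), the initial packets contribute $O(\varepsilon_0)$, as does $\phi^{\rm ref}$.

Since $\Phi_\pm-q_\pm\phi$ is quadratic in $\phi$, the sources $\zeta_j\partial_t\Psi_\pm$ have masses $O((\varepsilon_0+\varepsilon^2)\ell_j\langle s_j\rangle^{-2})$. Sum (3.13) for the free flow. After division by $\varepsilon_0+\varepsilon^2$, the bounds are $1$ for no derivative, $\langle t\rangle^{-1}$ for one, and $\langle t\rangle^{-3/2}$ for two or three. The local term $G(e^{-z}\Psi_\pm)$ is handled by (2.8).

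It remains to estimate $\sum_jQ_j$. We drop the species index, and sum only over packets already born.

**Step 2. No derivatives.** By (3.14) and $\tau_j\lesssim\langle t\rangle$, for every $s_*>0$,
$$\sum_{\langle s_j\rangle\ge s_*}\|Q_j\|_{X,t}\lesssim\varepsilon^2\min\big(1,s_*^{-1+2\delta}\big).\tag{5.4}$$

**Step 3. Two or three derivatives.** We claim that
$$\sum_j\big(\|\partial^2Q_j\|_{X,t}+\|\partial^3Q_j\|_{Y,t}\big)\lesssim\varepsilon^{1.1}\langle t\rangle^{-\gamma}.\tag{5.5}$$
Let $\tau_*=\varepsilon^{-1/10}\langle t\rangle^{3/5}$. For $\tau_j>\tau_*$, apply (3.13) to $h_j$ and $h_j^0$ separately. The two parts of $\Gamma$ contribute
$$\langle t\rangle^{1/2}\sum_{\tau_j>\tau_*}m_j\tau_j^{-2}\lesssim\frac{\varepsilon\langle t\rangle^{-1/2+\delta}}{\tau_*}=\varepsilon^{1.1}\langle t\rangle^{-1.1+\delta},$$
$$\varepsilon\langle t\rangle^{-\gamma}\sum_j\frac{m_j}{\ell_j}\lesssim\varepsilon^2\langle t\rangle^{-\gamma}\int_0^\infty\langle s\rangle^{-1+\delta-1/50}ds\lesssim\varepsilon^2\langle t\rangle^{-\gamma}.$$

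For $\tau_j\le\tau_*$, use (3.14). If $\tau_*\le\langle t\rangle/10$, these packets have $\langle s_j\rangle\approx\langle t\rangle$. Their contribution is at most a constant times
$$\varepsilon\langle t\rangle^{-1+\delta}\tau_*\big(\varepsilon\langle t\rangle^{-2+\delta}\tau_*\big)^{0.48}=\varepsilon^{1.332}\langle t\rangle^{-1.072+1.48\delta}.$$
Otherwise $\langle t\rangle\lesssim\varepsilon^{-1/4}$, and
$$\sum_jm_jd_j^{0.48}\lesssim\varepsilon^{1.48}\lesssim\varepsilon^{1.2}\langle t\rangle^{-\gamma}.$$
Since $\gamma=1.05$ and $\delta\le10^{-3}$, this proves (5.5).

**Step 4. One derivative.** Fix $t$ and put $s_*=\varepsilon^{1/10}\langle t\rangle^{0.99}$. Packets with $\langle s_j\rangle<s_*$ have $\tau_j\approx\langle t\rangle$. By (3.13), they contribute
$$O\big(\varepsilon s_*^\delta\langle t\rangle^{-1}\big)=O\big(\varepsilon^{1+\delta/10}\langle t\rangle^{-1+0.99\delta}\big).$$
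For the sum of the remaining packets, use Taylor's formula with step $\langle t\rangle^{0.03}$, keeping $s_*$ fixed. By (5.4) and (5.5), its first derivatives are
$$O\big(\varepsilon^{1.9}\langle t\rangle^{-1.02+2\delta}+\varepsilon^{1.1}\langle t\rangle^{-1.02}\big)$$
in $\|\cdot\|_{X,t}$. ∎

### 5.3. Scattering and uniqueness

Let $\phi\in\mathfrak B$ and $F=F^\phi$. Summing (3.9) over all packets, and using the transport equation and (3.16), we obtain
$$|h|\lesssim\varepsilon e^{-\mathcal E/2},\qquad|\partial h|+|\Theta h|+\frac{|\nabla_wh|+|Sh|+p|\partial_uh|}{\langle t\rangle}\lesssim\varepsilon e^{-\mathcal E/3}.\tag{5.6}$$

**Lemma 15.** *Estimate (2.7) holds with $\varepsilon$ in place of $\varepsilon_0$.*

*Proof.* The free flow preserves $\mu$, and $|F-\mu-h|\lesssim\varepsilon\langle t\rangle^{-2+\delta}$. So it suffices to compare $h(t)\circ\mathcal Z^0_t$ with $h(t')\circ\mathcal Z^0_{t'}$ for $t'>t$.

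If $\mathcal E\ge3\log\langle t\rangle$, both are $O(\varepsilon/\langle t\rangle)$. Otherwise, the factors hidden in $\lessapprox$ are $O(\langle t\rangle^\delta)$. Start from the free trajectory at time $t'$ and follow the true characteristic back to time $t$. This changes $h$ by $O(\varepsilon\langle t\rangle^{-2+\delta})$.

By Lemma 4, the resulting point differs from the free one at time $t$ by
$$|\Delta y|+p|\Delta\theta|\lessapprox\varepsilon\langle t\rangle^{-1+\delta},\qquad|\Delta w|+|\Delta\log U_0|\lessapprox\varepsilon\langle t\rangle^{-2+\delta}.$$
In the coordinates $(y,\theta,w,\log U_0)$ we have $\partial_\theta=\Lambda\Theta$. By (5.6), the corresponding derivatives of $h(t)$ are $O(\varepsilon)$, $O(\varepsilon p)$, $O(\varepsilon\langle t\rangle)$ and $O(\varepsilon\langle t\rangle)$. The difference is therefore $O(\varepsilon\langle t\rangle^{-1+2\delta})$, uniformly in $t'$. ∎

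**Lemma 16.** *If $\phi\in\mathfrak B$ and $\phi=\mathcal V[\phi]$, then $(F,\phi)$ is the only Lagrangian solution with its initial data.*

*Proof.* Let $(F',\phi')$ be another one, and fix a bounded time interval. Put
$$N(t)=\sum_\pm\|(1+\mathcal E)^2(F_\pm-F'_\pm)(t)\|_{L^2}.$$
The horizontal Fourier kernel of $\nabla G$ is bounded. By Plancherel's theorem and the Cauchy–Schwarz inequality,
$$\sup_z\|\nabla(\phi-\phi')(t,\cdot,z)\|_{L^2_y}\lesssim N(t).$$
By (5.6),
$$\int(1+\mathcal E)^4|\nabla_vF_\pm|^2dv\lesssim(1+z^{-1/2})e^{-z/4},$$
and the right side is integrable in $z$.

Along the flow of $\phi'$, the derivative of $F_\pm-F'_\pm$ is $c_\pm q_\pm\nabla(\phi-\phi')\cdot\nabla_vF_\pm$. This flow preserves measure and changes $1+\mathcal E$ by a bounded factor. Hence $N(t)\lesssim\int_0^tN$, and $N=0$. ∎

### 5.4. Proof of the main theorem

By Propositions 12 and 14, $\mathcal T\phi$ satisfies (3.1) with $C_1(\varepsilon_0+\varepsilon^{1+\delta/10})$ in place of $\varepsilon$. Take $\varepsilon=2C_1\varepsilon_0$, with $C_1$ large enough that $\phi^{\rm ref}\in\mathfrak B$. If $\varepsilon_0$ is small, $\mathcal T\phi$ satisfies (3.1). Lemma 13 then gives $\mathcal T\mathfrak B\subset\mathfrak B$.

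The set $\mathfrak B$ is nonempty and convex, and it is compact for locally uniform convergence. If $\phi_n\to\phi$ in $\mathfrak B$, the convergence also holds in $C^1_{\rm loc}$. The solutions of (3.5) then converge. By (3.9) and dominated convergence, every limit point of $\mathcal T\phi_n$ solves (5.1). That equation has only one solution, so $\mathcal T$ is continuous.

The Schauder–Tychonoff theorem gives a fixed point $\phi=\mathcal V[\phi]$. Since $\int G(x,x')\,dy'=\min(z,z')$, (3.2) gives
$$|\nabla_y\phi|\lesssim\varepsilon\langle t\rangle^{-5/2+\delta}.$$
Together with (3.1), this proves (2.5). Estimates (5.6) and (3.12) give (2.6).

The characteristic vector field is locally Lipschitz and divergence free. Specular reflection preserves its boundary flux, and Lemma 4 excludes grazing. So the solution is Lagrangian. Lemmas 15 and 16 give (2.7) and uniqueness. ∎

## Appendix A. Green's function of the half space

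Let $N_\pm=(4\pi)^{-1}\big(|y-y'|^2+(z\pm z')^2\big)^{-1/2}$, so that $G=N_--N_+$. The mean value theorem gives
$$|\nabla_xG|\lesssim\frac{\min(1,z'/|x-x'|)}{|x-x'|^2},\qquad|\nabla_{x'}G|\lesssim\frac{\min(1,z/|x-x'|)}{|x-x'|^2},\qquad|\nabla^2N_\pm|\lesssim\frac1{|x-x'|^3};$$
compare [15, Appendix A]. Derivatives of the source are transferred to $G$ by parts. There is no boundary term for the first derivative, since $G=0$ at $z'=0$.

Regard $G(y)$ as an operator in the vertical variable. Integration in $z'$ gives
$$\begin{aligned}\|G(y)\|_{V\to X}+\|\nabla_{x'}G(y)\|_{V\to Y}&\lesssim\min(|y|^{-1},|y|^{-3}),\\ \|\nabla_yG(y)\|_{V\to X}+\|\nabla_y^2G(y)\|_{V\to Y}&\lesssim\min(|y|^{-2},|y|^{-3}).\end{aligned}\tag{A.1}$$
If the source is measured in $\|\cdot\|_*$, the first line holds with $|y|^{-3/2}$ in place of $|y|^{-1}$. This is locally integrable on $\mathbb R^2$, so (2.2) proves (2.8).

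For (2.9), consider first an operator with kernel $\nabla_y\nabla N_\pm$. The region $|y-y'|>r$ contributes $O(\log(2/r)\|g\|_{V,t}W_t)$, uniformly in $z$. In the region $|y-y'|\le r$, integrate by parts in $y'$. The boundary term is $O(\|g\|_{V,t}W_t)$. The interior term is $O(r^{1/2}\|\nabla_yg\|_{*,t}W_t)$.

This covers every case in (2.9) that has a tangential derivative. The remaining cases follow from
$$\partial_zG\partial_zg=-g-\Delta_y(N_-+N_+)g,\qquad G\partial_z^2g=-g+e^{-z|\nabla_y|}g(\cdot,0)-G\Delta_yg,$$
together with $e^{-z|\nabla_y|}W_t=W_{t+z}\le(1+z)W_t$. In all our uses of the second identity, $g$ has a trace at $z=0$. ∎
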